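\documentclass[a4paper,10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{Rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Non Existence for the Compressible Euler Equations in $H^{d/2+1}$\\ via Multiscale Shear}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The classical local theory of the compressible Euler equations requires data in $H^s(\R^d)$ with $s>d/2+1$. We prove that it fails at $s=d/2+1$, in every dimension $d\ge2$ and for a general equation of state. Given any smooth solution on $[0,T]$, we perturb its datum by an arbitrarily small amount in $H^{d/2+1}$. The perturbed problem has a unique entropy solution on $[0,T]$, which contains no shock. At every positive time, its vorticity lies outside $H^{d/2}$ on every ball.

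We also show that generic $H^{d/2+1}$ data have no solution in that space, and that non existence can be caused by the entropy alone, with smooth initial velocity and pressure. In three dimensions, the conditions $H^{3/2+}$ on the vorticity and $H^{5/2+}$ on the entropy, which Andersson and Zhang expected to be optimal, therefore cannot be relaxed to their endpoints.

The proof superposes many weak Kelvin wave packets with a common direction and widely separated scales. Along one particle trajectory they add up to an explicit shear of any prescribed strength, while their total critical norm tends to zero.
\end{abstract}

\tableofcontents

\section{Introduction}

An inviscid compressible fluid in $\R^d$, $d\ge 2$, obeys the system
\begin{equation}\label{eq:euler}
\begin{cases}
\partial_t\rho+\dv(\rho u)=0,\\
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla p=0,\\
\partial_t\big(\rho(e+\tfrac12|u|^2)\big)+\dv\big(\rho(e+\tfrac12|u|^2)u+pu\big)=0,
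\end{cases}
\end{equation}
where $\rho>0$ is the density, $u$ the velocity and $p$ the pressure. The internal energy $e=e(V,S)$ is a smooth function of the specific volume $V=1/\rho\in(0,\infty)$ and of the entropy $S\in\R$, and $p=-e_V$. We make the usual assumptions that $e_S>0$ and that the Hessian of $e$ is positive definite. The ideal gas $p=\rho^\gamma \mathrm e^S$, $\gamma>1$, is an example.

We also treat barotropic fluids, for which $p=P(\rho)$ with $P$ smooth and $P'>0$. In that case the third equation is dropped, as is everything below that refers to $S$.

We use $U=(p,u,S)$ as the unknown, and write $\mathcal O$ for the open set of admissible states. For regular solutions, \eqref{eq:euler} is equivalent to
\begin{equation}\label{eq:ql}
\begin{cases}
\partial_tp+u\cdot\nabla p+K\dv u=0,\\
\partial_tu+u\cdot\nabla u+V\nabla p=0,\\
\partial_tS+u\cdot\nabla S=0.
\end{cases}
\end{equation}
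Here $V$ and the bulk modulus $K=Ve_{VV}$ (or $K=\rho P'$) are smooth positive functions of $(p,S)$. We abbreviate \eqref{eq:ql} as $\partial_tU+\sum_jM_j(U)\partial_jU=0$. The matrix $\Sigma(U)=\operatorname{diag}(K^{-1},V^{-1}I,1)$ makes every $\Sigma M_j$ symmetric. Throughout,
\[
s_*=\frac d2+1,\qquad \omega=\curl u=\nabla u-(\nabla u)^T,
\]
and $\bar U=(\bar p,0,\bar S)\in\mathcal O$ is a fixed state at infinity.

A \emph{smooth solution} on $[0,T]$ takes values in a compact subset of $\mathcal O$ and satisfies $U-\bar U\in C([0,T];H^n)$ for all $n$. An \emph{entropy solution} takes values in a compact subset of $\mathcal O$, as does its datum, and satisfies $U-\bar U\in L^\infty(0,T;L^2)$. It solves \eqref{eq:euler} and
\[
\partial_t(\rho S)+\dv(\rho Su)\ge0
\]
in the sense of distributions, initial data included. For barotropic fluids the local energy inequality replaces the last condition.

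\subsection{Motivations and earlier results}

\noindent\textbf{Local theory for compressible flows.}
By the theorems of Kato \cite{Kato} and Majda \cite{Majda}, system \eqref{eq:ql} is locally well posed in $H^s$ for $s>s_*$. The same holds in the Besov space $B^{s_*}_{2,1}$, see \cite{Chae} and \cite[Chapter 4]{BCD}. Sound waves disperse, and for irrotational isentropic flows the result of Smith and Tataru \cite{ST} lowers the exponent to $s>2$ when $d=3$ and to $s>7/4$ when $d=2$.

Flows with vorticity were treated below $s_*$ by Disconzi, Luo, Mazzone and Speck \cite{DLMS}, Wang \cite{Wang}, Andersson and Zhang \cite{AZ}, and Zhang \cite{Zhang}. All these works require extra regularity of the transported quantities. For instance, \cite{AZ} proves local well-posedness in $\R^3$ when
\begin{equation}\label{eq:AZ}
\text{velocity and density}\in H^{5/2},\qquad \text{vorticity}\in H^{3/2+\epsilon},\qquad\text{entropy}\in H^{5/2+\epsilon},\qquad \epsilon>0.
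\end{equation}
Its authors expect the exponents $\frac32+$ and $\frac52+$ to be the optimal ones, by analogy with incompressible flows.

The known counterexamples are acoustic and lie strictly below $s_*$. They reach $H^2(\R^3)$ and $H^{7/4}(\R^2)$, see Lindblad \cite{Lindblad}, An, Chen and Yin \cite{ACY3,ACY2}, and Deng and Shao \cite{DS}. To our knowledge, it has remained open whether \eqref{eq:euler} is locally solvable in $H^{s_*}$.

\medskip
\noindent\textbf{The endpoint for incompressible flows.}
Bourgain and Li \cite{BL} proved that the incompressible Euler equations are ill posed in $H^{s_*}$. Shorter proofs are due to Elgindi and Jeong \cite{EJ} and to Kim and Jeong \cite{KJ}. Bianchini, C\'ordoba and Mart\'inez-Zoroa \cite{BCMZ} treated the stable porous media equation. Bianchini and Mart\'inez-Zoroa \cite{BMZ} treated the stable Boussinesq system, perturbing only the density. In all these works, odd symmetries produce a hyperbolic stagnation point.

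\medskip
\noindent\textbf{Contribution of this paper.}
We settle the endpoint problem for \eqref{eq:euler}, separately for the vorticity and for the entropy. A low Mach number rescaling of the smooth examples of \cite{BL} is a natural route to norm inflation near a constant state. We need more, since we work near an arbitrary smooth solution, at every point and at every time. No symmetry is available there.

We replace the hyperbolic point by a shear carried by a particle. Parallel plane waves do not interact, so the effect of many weak parallel packets can be computed explicitly. Circulation conservation then shows that the resulting deformation is large at all positive times.

Several ingredients come from earlier work.
\begin{itemize}
\item The use of many scales, whose strengths add in $\ell^1$ while their norms add in $\ell^2$, followed by an oscillation that detects the deformation, goes back to \cite{BL}. We use it in the inductive form of \cite{BCMZ,BMZ}, where each scale is chosen after the previous solution is known. The baroclinic effect behind Theorem \ref{thm:generic}(b) is the compressible counterpart of the one in \cite{BMZ}.
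\item Deng and Shao \cite{DS} insert many weak \emph{acoustic} layers that follow an explicitly solvable path, and then a final packet. Ban, Guo and Zhang \cite{BGZ} compare small incompressible packets with linear profiles in moving rescaled coordinates.
\item The wave equations \eqref{eq:kelvin} and the exactness of plane waves are classical \cite{CC,LH}. Such waves also underlie recent blow-up constructions, see \cite{ABC}. Our energy estimate is of the type introduced by Klainerman and Majda \cite{KM}.
\end{itemize}

\subsection{Main results}

For a ball $B$, we write $B^{d/2}_{2,\infty}(B)$ for the space of restrictions to $B$ of elements of $B^{d/2}_{2,\infty}(\R^d)$. It contains $H^{d/2}(B)$. Recall also that $H^{s_*}=B^{s_*}_{2,2}$.

\begin{thm}[Strong ill-posedness in $H^{d/2+1}$ near every smooth solution]\label{thm:main}
Let $d\ge2$, let $U^0$ be a smooth solution on $[0,T]$, and let $1<q<\infty$ and $\eta>0$. There is a datum $U_{\rm in}$ with
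\[
U_{\rm in}-U^0(0)\in\bigcap_{q'>1}B^{s_*}_{2,q'},\qquad \|U_{\rm in}-U^0(0)\|_{B^{s_*}_{2,q}}\le\eta,
\]
which has an entropy solution $U$ on $[0,T]$ with the following properties.
\begin{enumerate}[{\rm(i)}]
\item \textbf{Regularity:} $U-\bar U\in C([0,T];H^s)$ for every $s<s_*$. In particular $U(t)\in C^\alpha$ for every $\alpha<1$.
\item \textbf{Instantaneous loss, everywhere:} for every $t\in(0,T]$ and every ball $B\subset\R^d$,
\[
\omega(t)\notin B^{d/2}_{2,\infty}(B),\qquad\text{and hence}\qquad u(t)\notin H^{s_*}(B).
\]
\item \textbf{Uniqueness:} every entropy solution with datum $U_{\rm in}$ coincides with $U$ on their common interval of existence.
\end{enumerate}
The initial pressure is not perturbed, and the perturbation of the velocity is divergence free. If the entropy of $U^0$ is constant, it is not perturbed either.
\end{thm}

\begin{thm}[Generic non existence]\label{thm:generic}
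Let $d\ge2$ and $1<q<\infty$.
\begin{enumerate}[{\rm(a)}]
\item \textbf{Vorticity.} Consider the $\mathcal O$-valued data in $\bar U+B^{s_*}_{2,q}$. For a residual set of them, every entropy solution satisfies
\[
\omega\notin L^\infty\big(0,\tau;B^{d/2}_{2,\infty}(B)\big)\qquad\text{for all $\tau>0$ and all balls $B$.}
\]
\item \textbf{Entropy.} Assume that $V_S\ne0$ on $\mathcal O$, as for the ideal gas. Fix $p_{\rm in}$ and $u_{\rm in}$ with $p_{\rm in}-\bar p,\ u_{\rm in}\in\bigcap_nH^n$. Consider the $S_{\rm in}\in\bar S+B^{s_*}_{2,q}$ for which $(p_{\rm in},u_{\rm in},S_{\rm in})$ is $\mathcal O$-valued. For a residual set of them, every entropy solution satisfies
\[
\nabla S\notin L^\infty\big(0,\tau;B^{d/2}_{2,\infty}(B)\big)
\]
for all $\tau>0$ and all balls $B$ on which $p_{\rm in}$ is not constant.
\end{enumerate}
\end{thm}

\begin{Rmk}[\textbf{The exact threshold}]
Together with \cite{Chae,BCD}, Theorem \ref{thm:main} shows that \eqref{eq:euler} is locally solvable in $B^{s_*}_{2,q}$, $1\le q\le\infty$, if and only if $q=1$. This is already so for small barotropic data. The failure is not caused by shocks, since the solution in Theorem \ref{thm:main} is continuous.
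\end{Rmk}

\begin{Rmk}[\textbf{The exponents in \eqref{eq:AZ}}]
Let $d=3$ and $q=2$. With $U^0=\bar U$, Theorem \ref{thm:main} gives data of constant density and entropy, with velocity in $H^{5/2}$, whose vorticity leaves $H^{3/2}$ at once. With $u_{\rm in}=0$, Theorem \ref{thm:generic}(b) gives data without vorticity, with density and entropy in $H^{5/2}$, for which no solution keeps its entropy bounded in $H^{5/2}$. So neither $\epsilon$ in \eqref{eq:AZ} can be set to zero. We do not address how far the regularity of the acoustic part can be lowered.
\end{Rmk}

\subsection{Notation and two classical facts}

We write $(\nabla u)_{ij}=\partial_ju_i$ and $(b\otimes k)_{ij}=b_ik_j$. The orthogonal projection onto $k^\perp$ is $P_k$, and $|k\wedge l|$ is the area spanned by $k$ and $l$. We fix an integer $m>s_*$. Constants may always depend on $d$ and on the equation of state.

Fix $0\le\phi\in C_c^\infty(B(0,\frac12))$ with $\int\phi=1$. Put $\varphi=\Delta^d\phi$ and $\varphi_h=h^{-d}\varphi(\cdot/h)$. Then $|\hat\varphi(\xi)|\le C\min(1,|\xi|^{2d})$, and $|\hat\varphi|\ge c>0$ on $\{\frac12\le|\xi|\le2\}$. For a ball $B$ of radius $r$, set
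\[
[f]_B=\sup_{0<h\le r}h^{-d/2}\|\varphi_h*f\|_{L^2(B)}.
\]
This quantity depends only on the restriction of $f$ to the doubled ball $2B$. Summing over dyadic blocks gives
\begin{equation}\label{eq:semi}
[f]_B\le C\|f\|_{B^{d/2}_{2,\infty}(2B)}.
\end{equation}

We use the following two results without proof.
\begin{itemize}
\item \textbf{Local existence and continuation} \cite[Chapter 2]{Majda}. An $\mathcal O$-valued datum in $\bar U+\bigcap_nH^n$ has a unique smooth solution for a short time. This solution can be continued as long as its values stay in a compact subset of $\mathcal O$ and $\nabla U$ stays bounded.
\item \textbf{Weak--strong stability} \cite{Daf,DiP}. Let $U$ be a smooth solution on $[0,T]$ and let $\cK\subset\mathcal O$ be compact. There is a constant $C(U,\cK)$ such that every entropy solution $U'$ with values and datum in $\cK$ satisfies
\begin{equation}\label{eq:ws}
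\|U'(t)-U(t)\|_{L^2}\le C(U,\cK)\,\|U'(0)-U(0)\|_{L^2}
\end{equation}
for almost every $t$ at which both are defined. The result applies because $-\rho S$, or the energy in the barotropic case, is a uniformly convex function of the conserved variables on compact sets.
\end{itemize}
We fix an increasing sequence of compact sets $\cK_n\subset\mathcal O$ whose interiors cover $\mathcal O$.

\section{Constructing a shear along a trajectory}\label{sec:ode}

This section involves only ordinary differential equations. We compute how a short wave changes the gradients seen by one particle, and how the changed gradients amplify a second wave.

\subsection{Kelvin waves}

\begin{Def}
A \emph{history} is a continuous map $\cH=(A,G,g):[0,T]\to\R^{d\times d}\times\R^d\times\R^d$, and $\|\cH\|$ is its supremum norm. Its \emph{deformation} $F$ solves $\dot F=AF$, $F(0)=I$.

Let $U$ be a smooth solution and let $X(t)$ be the particle trajectory with $X(0)=x_0$. The history of $U$ at $x_0$ is
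\[
\cH[U](t)=\big(\nabla u,\ \nabla S,\ -V_S\nabla p\big)(t,X(t)).
\]

A \emph{mode} is a triple $\zeta=(k_0,b_0,\theta_0)\in\R^d\times\R^d\times\R$ with $|k_0|=1$, $b_0\cdot k_0=0$ and $|b_0|,|\theta_0|\le1$.
\end{Def}

For barotropic fluids, $G$, $g$ and $\theta_0$ are always zero. Given a history and a mode, we solve
\begin{equation}\label{eq:kelvin}
\dot k=-A^Tk,\qquad \dot b=-Ab+\theta g+\lambda k,\qquad\dot\theta=-G\cdot b,\qquad
\lambda=\frac{2k\cdot Ab-\theta\,k\cdot g}{|k|^2},
\end{equation}
with $(k,b,\theta)(0)=\zeta$. Then $k=F^{-T}k_0$, and the choice of $\lambda$ ensures that $k\cdot b\equiv0$. The equations for $(b,\theta)$ are linear. Thus, on the set $\|\cH\|\le R$ and for bounded initial values with $\frac34\le|k(0)|\le\frac54$, the quantities $|k|$, $|k|^{-1}$, $|b|$, $|\theta|$ are bounded. They depend on $\cH$ and on the initial values in a Lipschitz way. The constants depend only on $R$ and $T$.

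We define a new history and two amplification factors by
\[
\cN(\cH,\zeta)=(b\otimes k,\ \theta k,\ 0),\qquad
\Gamma_\omega=(\det F)^{1/2}|k|^{s_*}|b|,\qquad
\Gamma_S=(\det F)^{1/2}|k|^{s_*}|\theta|.
\]

\begin{lem}\label{lem:line}
For every $\mu\in\R$, we have $\cN\big(\cH+\mu\cN(\cH,\zeta),\zeta\big)=\cN(\cH,\zeta)$.
\end{lem}

\begin{proof}
Replace $A$ by $A+\mu\,b\otimes k$ and $G$ by $G+\mu\theta k$. Since $k\cdot b=0$, none of $A^Tk$, $Ab$ and $G\cdot b$ changes. So the same functions $(k,b,\theta)$ solve \eqref{eq:kelvin}.
\end{proof}

\subsection{Amplification produced by the velocity}

\begin{lem}\label{lem:vel}
Let $\cH$ be a history with $G\equiv0$ and with $A(t)$ symmetric for all $t$. Put
\[
\zeta=(e_1,e_2,0),\qquad\zeta'=(e_2,e_1,0),\qquad\cH_\mu=\cH+\mu\cN(\cH,\zeta).
\]
For every $t_0\in(0,T]$, the factor $\Gamma_\omega$ of the pair $(\cH_\mu,\zeta')$ tends to infinity as $\mu\to\infty$, uniformly on $[t_0,T]$.
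\end{lem}

\begin{proof}
Let $(k,b,\theta)$ correspond to $(\cH,\zeta)$. Then $\theta\equiv0$ and $k=F^{-T}e_1$. Put $l=F^{-T}e_2$. As $A$ is symmetric,
\[
\frac{d}{dt}(F^Tb)=F^T(A^T-A)b+\lambda e_1=\lambda e_1 .
\]
Hence $b\in l+\R k$, that is, $b=P_kl\ne0$. The vector $\beta(t)=\int_0^tF^{-1}b\,d\tau$ therefore satisfies
\[
\beta_1=\int_0^tk\cdot b\,d\tau=0,\qquad\beta_2=\int_0^tl\cdot b\,d\tau=\int_0^t|b|^2\,d\tau .
\]
In particular $\beta_2\ge\beta_2(t_0)>0$ on $[t_0,T]$.

We have $\cH_\mu=(A_\mu,0,g)$ with $A_\mu=A+\mu\,b\otimes k$. Its deformation is
\[
F_\mu=F(I+\mu\,\beta\otimes e_1).
\]
Indeed, this matrix satisfies $F_\mu^Tk=e_1$, so $\dot F_\mu=AF_\mu+\mu\,b\otimes e_1=A_\mu F_\mu$. Since $\beta_1=0$, it follows that
\[
\det F_\mu=\det F,\qquad F_\mu^{-T}e_1=k,\qquad F_\mu^{-T}e_2=l-\mu\beta_2k .
\]

Now let $(k',b',\theta')$ correspond to $(\cH_\mu,\zeta')$. Then $\theta'\equiv0$ and $k'=l-\mu\beta_2k$. Because $b-k'\in\R k$,
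\[
A_\mu^T-A_\mu=\mu(k\otimes b-b\otimes k)=\mu(k\otimes k'-k'\otimes k).
\]
Using $k'\cdot b'=0$, we get $(A_\mu^T-A_\mu)b'=-\mu(k\cdot b')k'$, and so
\[
\frac d{dt}(F_\mu^Tb')=F_\mu^T(A_\mu^T-A_\mu)b'+\lambda'e_2\in\R e_2 .
\]
Thus $b'\in k+\R k'$, that is, $b'=P_{k'}k$. This gives $|k'||b'|=|k'\wedge k|=|l\wedge k|$, and
\[
\Gamma_\omega=(\det F)^{1/2}\,|l\wedge k|\;|l-\mu\beta_2k|^{d/2}.
\]
The first two factors are positive, continuous and independent of $\mu$. The last one tends to infinity uniformly on $[t_0,T]$.
\end{proof}

\subsection{Amplification produced by the entropy}

\begin{lem}\label{lem:ent}
Let $\cH$ be a history with $g(0)\neq0$, and let $\Lambda>0$ and $t_0\in(0,T]$. There exist modes $\zeta,\zeta'$, both with $b_0=0$, a number $\mu>0$, and a compact interval $I\subset(0,t_0)$ of positive length, such that the factor $\Gamma_S$ of the pair $(\cH+\mu\cN(\cH,\zeta),\zeta')$ is at least $\Lambda$ on $I$.
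\end{lem}

\begin{proof}
Choose orthonormal coordinates in which $g(0)=g_0e_2$ with $g_0>0$. Take $\zeta=(e_1,0,1)$ and $\zeta'=(e_2,0,1)$. The solution of \eqref{eq:kelvin} for $(\cH,\zeta)$ satisfies, as $t\to0$,
\[
k=e_1+o(1),\qquad\theta=1+o(1),\qquad b=g_0te_2+o(t).
\]
Write $\cH+\mu\cN(\cH,\zeta)=(A_\mu,G_\mu,g)$, and let $(k',b',\theta')$ be the solution for this history and the mode $\zeta'$. Put $\nu=\sqrt{\mu g_0}$ and $\tau=\nu t$. As functions of $\tau$, the quantities $(k',\nu b'/g_0,\theta')$ solve \eqref{eq:kelvin} with the history
\[
\big(\nu^{-1}A_\mu,\ \mu^{-1}G_\mu,\ g_0^{-1}g\big)(\tau/\nu).
\]
As $\mu\to\infty$, this history converges to $(\tau\,e_2\otimes e_1,\ e_1,\ e_2)$, uniformly for bounded $\tau$. The limit matrix has zero trace. By continuous dependence, $\Gamma_S(\tau/\nu)\to|\tilde k(\tau)|^{s_*}|\tilde\theta(\tau)|$ locally uniformly, where $(\tilde k,\tilde b,\tilde\theta)$ solves the limit system with initial value $\zeta'$.

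We have $\tilde k=e_2-\frac{\tau^2}2e_1$. The vector $\tilde b$ stays in the plane of $e_1,e_2$, and $\tilde b_2=\frac{\tau^2}2\tilde b_1$. With $\Omega=-|\tilde k|^2\tilde b_1=-\tilde b_1-\frac{\tau^2}{2}\tilde b_2$, the system reduces to
\[
\frac{d\Omega}{d\tau}=-\frac{\tau^2}2\tilde\theta,\qquad\frac{d\tilde\theta}{d\tau}=\frac{\Omega}{1+\tau^4/4},\qquad(\Omega,\tilde\theta)(0)=(0,1).
\]

We claim that $D=\sup_{\tau\ge1}\tau^4|\tilde\theta|$ is infinite. Suppose it is finite. Then $\Omega$ has a limit $\Omega_\infty$, and
\[
\tilde\theta(\tau)=-\int_\tau^\infty\frac{\Omega(\tau')}{1+\tau'^4/4}\,d\tau'=-\big(\tfrac43\Omega_\infty+o(1)\big)\tau^{-3}.
\]
This forces $\Omega_\infty=0$. Integrating both equations from infinity gives $|\Omega|\le D/(2\tau)$ and then $|\tilde\theta|\le D/(2\tau^4)$ for $\tau\ge1$. Hence $D=0$, so $(\Omega,\tilde\theta)$ vanishes for $\tau\ge1$. This is impossible for a nonzero solution of a linear system.

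Since $s_*\ge2$, we have $|\tilde k|^{s_*}\ge\tau^4/4$. By the claim, $|\tilde k|^{s_*}|\tilde\theta|\ge2\Lambda$ on some compact interval $\tilde I\subset(0,\infty)$ of positive length. It remains to take $\mu$ large and $I=\nu^{-1}\tilde I$.
\end{proof}

\section{Inner approximation and gluing of layers}\label{sec:glue}

We now show that the histories of Section \ref{sec:ode} are approximated by exact smooth solutions, at an arbitrarily small cost in the critical norm.

\subsection{A single layer}

Let $\zeta=(k_0,b_0,\theta_0)$ be a mode and let $0<\delta\le\frac14$. Choose $0\le\chi\in C_c^\infty(B(k_0,\delta))$ with $\int\chi=1$, and put $\kappa=\|\chi\|_{L^2}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:kappa}
\kappa\ge|B(0,\delta)|^{-1/2}\ge1.
\end{equation}
Given a history $\cH$, let $(k,b,\theta)(t,\xi)$ solve \eqref{eq:kelvin} with initial value $(\xi,P_\xi b_0,\theta_0)$, for $\xi\in\supp\chi$. Define the profile
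\begin{equation}\label{eq:profile}
Z=(0,v,\Theta),\qquad(v,\Theta)(t,y)=\int(b,\theta)(t,\xi)\,\sin\big(k(t,\xi)\cdot y\big)\,\chi(\xi)\,d\xi,
\end{equation}
and the history
\[
\cN_\chi(\cH)=\big(\nabla v(t,0),\nabla\Theta(t,0),0\big)=\int(b\otimes k,\theta k,0)\,\chi\,d\xi .
\]
The function $Z(t)$ is Schwartz, uniformly in $t$, and $\dv v=0$. Its initial value $Z_0$ does not depend on $\cH$.

If $\|\cH\|,\|\cH'\|\le R$, then the bounds that follow \eqref{eq:kelvin}, together with Plancherel's theorem, give
\begin{equation}\label{eq:Zbounds}
\|Z(t)\|_{C^{m+1}}\le C_R,\qquad\|Z(t)\|_{H^{m+1}}\le C_R\,\kappa,\qquad
\|\cN_\chi(\cH)-\cN(\cH',\zeta)\|\le C_R\big(\|\cH-\cH'\|+\delta\big).
\end{equation}
Here $C_R$ depends only on $R$ and $T$, and in particular not on $\chi$.

A \emph{layer} of amplitude $a>0$ and scale $\eps\in(0,1]$ at $x_0$ is the function
\[
\ell_{a,\eps}(x)=a\,\eps\,Z_0\Big(\frac{x-x_0}{\eps}\Big).
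\]
Its Fourier transform is supported in $\{\frac34\le\eps|\xi|\le\frac54\}$, and $\|\ell_{a,\eps}\|_{L^2}\le Ca\kappa\,\eps^{s_*}$. For distinct scales $\eps_1,\dots,\eps_N\in\{4^{-n}:n\ge1\}$, we therefore have
\begin{equation}\label{eq:cost}
\Big\|\sum_{j=1}^N\ell_{a,\eps_j}\Big\|_{B^{s_*}_{2,q}}\le C\,a\,\kappa\,N^{1/q},
\end{equation}
where $C$ depends only on $d$.

\begin{lem}[Gluing one layer]\label{lem:glue}
Let $\cK\subset\mathcal O$ be compact and let $L,T>0$. There are constants $a_0\in(0,1]$ and $C_*$, depending only on $\cK,L,T$, with the following property.

Let $U$ be a smooth solution on $[0,T]$ with values in $\cK$ and with $|\nabla U|\le L$. Let $X$ and $\cH=\cH[U]$ be its trajectory and history at $x_0$. Let $Z$ be given by \eqref{eq:profile}, and assume that $0<a\le a_0$ and $a\kappa\le1$. Then, for all sufficiently small $\eps$, the solution $U^\eps$ with datum $U(0)+\ell_{a,\eps}$ is smooth on $[0,T]$. If we write
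\[
U^\eps(t,x)=U(t,x)+\eps W(t,y),\qquad y=\frac{x-X(t)}\eps,
\]
then
\begin{align}
\sup_t\|W-aZ\|_{H^m}&\le C_*a^2\kappa,\label{eq:g1}\\
\|\nabla U^\eps\|_{L^\infty}&\le\|\nabla U\|_{L^\infty}+a\|\nabla Z\|_{L^\infty}+C_*a^2\kappa,\label{eq:g2}\\
\|\cH[U^\eps]-\cH-a\,\cN_\chi(\cH)\|&\le C_*a^2\kappa.\label{eq:g3}
\end{align}
Moreover, $U^\eps-U\to0$ in $C([0,T];H^s)$ as $\eps\to0$, for every $s<s_*$.
\end{lem}

The threshold for $\eps$ may depend on $U$, $\chi$ and $a$. What matters is that $C_*$ involves no higher derivative of $U$.

\begin{proof}
In this proof $C$ depends only on $\cK,L,T$, whereas constants in $O(\eps)$ may depend on everything except $\eps$. Note that $\|\cH\|\le C$. The functions $U$ and $\nabla_xU$ are evaluated at $(t,X(t)+\eps y)$, and a subscript $X$ means evaluation at $(t,X(t))$.

\medskip
\noindent\textbf{The rescaled system.}
Subtracting the equations for $U^\eps$ and $U$ gives
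\begin{equation}\label{eq:W}
\partial_tW+\sum_j\cM_j[W]\,\partial_{y_j}W+\sum_j\big(\cM_j[W]-\cM_j[0]\big)\partial_{x_j}U=0,\qquad
\cM_j[W]=\frac{M_j(U+\eps W)-\dot X_jI}{\eps}.
\end{equation}
Write $W=(\varpi,w,\sigma)$ and $\mathcal D=\partial_t+\big(\eps^{-1}(u-\dot X)+w\big)\cdot\nabla_y$. Let $K^\eps,V^\eps$ be the values of $K,V$ at $U+\eps W$. Then \eqref{eq:W} reads
\begin{equation}\label{eq:Wcomp}
\begin{cases}
\mathcal D\varpi+\eps^{-1}K^\eps\dv_yw+w\cdot\nabla_xp+\eps^{-1}(K^\eps-K)\dv_xu=0,\\
\mathcal Dw+\eps^{-1}V^\eps\nabla_y\varpi+(\nabla_xu)w+\eps^{-1}(V^\eps-V)\nabla_xp=0,\\
\mathcal D\sigma+w\cdot\nabla_xS=0.
\end{cases}
\end{equation}

\medskip
\noindent\textbf{An approximate solution.}
With $\lambda$ as in \eqref{eq:kelvin}, define the Schwartz functions
\[
\Pi=\frac1{V_X}\int\lambda\cos(k\cdot y)\,\chi\,d\xi,\qquad
w_1=\frac1{K_X}\int\big(b\cdot(\nabla p)_X+\theta\,(K_S\dv u)_X\big)\frac{k}{|k|^2}\cos(k\cdot y)\,\chi\,d\xi .
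\]
The operator $\partial_t+Ay\cdot\nabla_y$ annihilates $k\cdot y$. So \eqref{eq:kelvin} gives
\begin{equation}\label{eq:inner}
\begin{cases}
K_X\dv w_1+v\cdot(\nabla p)_X+\Theta\,(K_S\dv u)_X=0,\\
\partial_tv+Ay\cdot\nabla v+V_X\nabla\Pi+Av-\Theta g=0,\\
\partial_t\Theta+Ay\cdot\nabla\Theta+G\cdot v=0.
\end{cases}
\end{equation}
Put
\[
W_{\rm ap}=a(\eps\Pi,\ v+\eps w_1,\ \Theta),
\]
and let $\mathcal R$ be the left side of \eqref{eq:Wcomp} evaluated at $W_{\rm ap}$.

The terms of order $\eps^{-1}$ vanish, because $\dv v=0$ and the first component of $W_{\rm ap}$ carries a factor $\eps$. For the other terms we use Taylor's formula at $X(t)$:
\[
\eps^{-1}(u-\dot X)=Ay+O(\eps|y|^2),\qquad\eps^{-1}(V^\eps-V)=a\Theta\,(V_S)_X+O(\eps\langle y\rangle),
\]
and similarly for the remaining coefficients and their $y$-derivatives. Every remainder is multiplied by, or contains, a Schwartz function. By \eqref{eq:inner},
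\[
\mathcal R=a^2\,(v\cdot\nabla)Z+O(\eps)\qquad\text{in }H^m,
\]
uniformly in $t$. From \eqref{eq:Zbounds} and $a\kappa\le1$ we obtain, for small $\eps$,
\begin{equation}\label{eq:res}
\|\mathcal R\|_{H^m}\le Ca^2\kappa+O(\eps),\qquad\|W_{\rm ap}\|_{H^{m+1}}\le C .
\end{equation}

\medskip
\noindent\textbf{The error estimate.}
The difference $\cE=W-W_{\rm ap}$ satisfies $\|\cE(0)\|_{H^m}=O(\eps)$ and
\begin{equation}\label{eq:E}
\partial_t\cE+\sum_j\cM_j[W]\,\partial_{y_j}\cE=-\mathcal R-\sum_j\big(\cM_j[W]-\cM_j[W_{\rm ap}]\big)\big(\partial_{y_j}W_{\rm ap}+\partial_{x_j}U\big).
\end{equation}
We work on a time interval on which $U^\eps$ is smooth and $\|\cE\|_{H^m}\le1$. There $\|W\|_{H^m}+\|W\|_{C^1}\le C$. Hence $|\nabla_xU^\eps|\le C$, and for small $\eps$ the values of $U^\eps$ lie in a fixed compact neighborhood of $\cK$ in $\mathcal O$.

Each $y$-derivative of $U$ or of $\nabla_xU$ produces a factor $\eps$. So, for small $\eps$, both functions have norm at most $C$ in $W^{m,\infty}(dy)$. The singular factor $\eps^{-1}$ is absent from the two expressions
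\begin{align*}
\nabla_y\cM_j[W]&=M_j'(U+\eps W)(\nabla_xU+\nabla_yW),\\
\cM_j[W]-\cM_j[W_{\rm ap}]&=\int_0^1M_j'(U+\eps W_{\rm ap}+\eps\tau\cE)\,d\tau\;\cE .
\end{align*}
Since $m-1>d/2$, the usual product and composition estimates show that the first expression has norm at most $C$ in $W^{m-1,\infty}+H^{m-1}$. They also show that the second has norm at most $C\|\cE\|_{H^m}$ in $H^m$. Therefore the right side of \eqref{eq:E} is bounded in $H^m$ by $\|\mathcal R\|_{H^m}+C\|\cE\|_{H^m}$, and
\[
\big\|[\partial_y^\alpha,\cM_j[W]]\,\partial_{y_j}\cE\big\|_{L^2}\le C\|\cE\|_{H^m}\qquad\text{for }|\alpha|\le m .
\]

The matrices $\Sigma(U^\eps)\cM_j[W]$ are symmetric. Returning to the variable $x$, we find
\[
\partial_t\big|_y\Sigma(U^\eps)+\sum_j\partial_{y_j}\big(\Sigma(U^\eps)\cM_j[W]\big)
=\partial_t\big|_x\Sigma(U^\eps)+\sum_j\partial_{x_j}\big((\Sigma M_j)(U^\eps)\big),
\]
and the right side is bounded by $C$. We apply $\partial_y^\alpha$ to \eqref{eq:E}, multiply by $\Sigma(U^\eps)\partial_y^\alpha\cE$, and integrate by parts. This gives
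\[
\frac d{dt}\sum_{|\alpha|\le m}\int\Sigma(U^\eps)\,\partial_y^\alpha\cE\cdot\partial_y^\alpha\cE\,dy\le C\|\cE\|_{H^m}^2+C\|\mathcal R\|_{H^m}^2 .
\]
By Gr\"onwall's inequality and \eqref{eq:res},
\[
\|\cE\|_{H^m}\le C_1a^2\kappa+O(\eps)\le C_1a+O(\eps),
\]
with $C_1\ge1$ depending only on $\cK,L,T$. Take $a_0=1/(4C_1)$. For small $\eps$ the last bound is at most $\frac12$. A continuity argument and the continuation criterion show that $U^\eps$ is smooth on $[0,T]$ and that the bound holds on the whole interval. Decreasing $\eps$ again gives \eqref{eq:g1}.

\medskip
\noindent\textbf{Consequences.}
Since $\nabla_xU^\eps=\nabla_xU+\nabla_yW$, estimate \eqref{eq:g2} follows from \eqref{eq:g1} and the embedding $H^m\subset C^1$. By scaling, $\|U^\eps-U\|_{H^s}\le C\eps^{s_*-s}$ for $0\le s\le m$. This proves the last assertion of the lemma.

Finally, let $X+\eps Y$ be the trajectory of $U^\eps$ from $x_0$. Then $Y(0)=0$ and
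\[
|\dot Y|\le C|Y|+\|w\|_{L^\infty}\le C|Y|+Ca,
\]
so $|Y|\le Ca$. Using \eqref{eq:g1} and the $C^2$ bound on $Z$, we get
\[
\big|\nabla U^\eps(t,X+\eps Y)-\nabla U(t,X)-a\nabla Z(t,0)\big|\le Ca^2+Ca^2\kappa+O(\eps).
\]
Also $U^\eps(t,X+\eps Y)=U(t,X)+O(\eps)$, and the pressure component of $Z$ is zero. In view of \eqref{eq:kappa}, this proves \eqref{eq:g3}.
\end{proof}

\subsection{Accumulating layers}

Fix a smooth solution $U$ on $[0,T]$, a point $x_0$, and exponents $q\in(1,\infty)$ and $s\in(d/2,s_*)$. For smooth solutions $U',U''$ on $[0,T]$, put
\begin{equation}\label{eq:dist}
\dist(U',U'')=\|U'(0)-U''(0)\|_{B^{s_*}_{2,q}}+\sup_{0\le t\le T}\|U'(t)-U''(t)\|_{H^s}.
\end{equation}
Let $\cK\subset\mathcal O$ be a compact neighborhood of the closure of the range of $U$. Since $s>d/2$, every solution close enough to $U$ takes values in $\cK$, and its trajectory from $x_0$ is uniformly close to that of $U$.

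\begin{Def}
A history $\cH$ is \emph{attainable} if there are smooth solutions $U_n$ on $[0,T]$, whose data differ from $U(0)$ by finite sums of layers, such that
\[
\dist(U_n,U)\to0,\qquad\sup_n\|\nabla U_n\|_{L^\infty}<\infty,\qquad\|\cH[U_n]-\cH\|\to0 .
\]
\end{Def}

The history $\cH[U]$ is attainable, with $U_n=U$. The next lemma is the only place where the assumption $q>1$ is used.

\begin{lem}\label{lem:acc}
If $\cH$ is attainable, then so is $\cH+\mu\cN(\cH,\zeta)$, for every mode $\zeta$ and every $\mu\in\R$. All the additional layers are built on $\zeta$, up to the sign of $(b_0,\theta_0)$.
\end{lem}

\begin{proof}
Changing the sign of $(b_0,\theta_0)$ changes the sign of $\cN$, so we may assume $\mu>0$. For $0\le\nu\le\mu$ put $\cH_\nu=\cH+\nu\cN(\cH,\zeta)$. Let $U_n$ be a sequence attaining $\cH$, and set
\[
R=1+\max_\nu\|\cH_\nu\|,\qquad L_0=\sup_n\|\nabla U_n\|_{L^\infty},\qquad L=L_0+C_R\mu+1,
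\]
with $C_R$ from \eqref{eq:Zbounds}. Let $a_0,C_*$ be given by Lemma \ref{lem:glue} for $\cK,L,T$.

We choose first $n$ large and $\delta$ small, which fixes $\chi$ and $\kappa$. We then choose a large integer $N$ and put $a=\mu/N$, so that $a\le a_0$ and $a\kappa\le1$.

Starting from $U^{(0)}=U_n$, we obtain $U^{(j+1)}$ from $U^{(j)}$ by adding a layer $\ell_{a,\eps_{j+1}}$ to the datum. The scale $\eps_{j+1}$ is a power of $\frac14$, smaller than the previous scales. It is taken so small that Lemma \ref{lem:glue} applies and that
\[
\sup_t\|U^{(j+1)}-U^{(j)}\|_{H^s}\le N^{-2}.
\]
For $n$ and $N$ large, all these solutions take values in $\cK$. Put
\[
\Delta_j=\|\cH[U^{(j)}]-\cH_{ja}\|,\qquad L_j=\|\nabla U^{(j)}\|_{L^\infty}\quad(j\ge1).
\]
The construction can proceed as long as $\Delta_j\le1$ and $L_j\le L$.

By Lemma \ref{lem:line}, $\cH_{(j+1)a}=\cH_{ja}+a\,\cN(\cH_{ja},\zeta)$. So \eqref{eq:g2}, \eqref{eq:g3} and \eqref{eq:Zbounds} give
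\[
\Delta_{j+1}\le(1+C_Ra)\Delta_j+C_Ra\delta+C_*a^2\kappa,\qquad L_{j+1}\le L_j+C_Ra+C_*a^2\kappa .
\]
For $j\le N$ it follows that
\[
\Delta_j\le \mathrm e^{C_R\mu}\Big(\Delta_0+C_R\mu\delta+\frac{C_*\mu^2\kappa}N\Big),\qquad
L_j\le L_0+C_R\mu+\frac{C_*\mu^2\kappa}N .
\]
With our order of choices, $\Delta_j$ is as small as we wish and $L_j\le L$. Hence all $N$ steps can be carried out. By \eqref{eq:cost},
\[
\dist(U^{(N)},U_n)\le C\mu\kappa\,N^{1/q-1}+N^{-1},
\]
which is also as small as we wish. The bound $L$ does not depend on $n$, $\delta$ or $N$. Therefore $\cH_\mu$ is attainable.
\end{proof}

\section{Iterative construction}

We keep the notation of the last subsection, and write $X$ for the trajectory of $U$ from $x_0$. One more layer converts a large amplification factor into a large norm.

\begin{lem}\label{lem:growth}
There are constants $C_0,c_0>0$, depending only on $d$, such that the following holds. Let $\cH$ be attainable, let $\zeta$ be a mode, and let $I\subset[0,T]$ be a compact interval. Suppose that the factor $\Gamma_\omega$ of $(\cH,\zeta)$ is at least $\Gamma>0$ on $I$.

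For all $\eta\in(0,1]$ and $r>0$, there are a smooth solution $U'$ on $[0,T]$ and a number $\varrho>0$ such that $\dist(U',U)\le C_0\eta$ and
\begin{equation}\label{eq:growth}
[\curl f]_B\ge c_0\eta\Gamma\qquad\text{whenever }t\in I,\quad B\supset B(X(t),r),\quad\|f-u'(t)\|_{L^2}\le\varrho .
\end{equation}
The same holds with $\Gamma_S$, $\nabla f$ and $S'$ in place of $\Gamma_\omega$, $\curl f$ and $u'$. The datum of $U'$ is obtained by adding one layer, built on $\zeta$, to the datum of a member of a sequence attaining $\cH$.
\end{lem}

\begin{proof}
We treat the velocity. For the entropy, replace $v,b$ by $\Theta,\theta$ throughout.

Let $U_n$ attain $\cH$, with $|\nabla U_n|\le L$, and let $a_0,C_*$ be given by Lemma \ref{lem:glue}. Let $(k,b,\theta)$ and $F$ correspond to $(\cH,\zeta)$. Let $(k_n,b_n,\theta_n)(t,\xi)$ and $F_n$ be the functions entering the profile \eqref{eq:profile} for the history $\cH[U_n]$. Let $X_n$ be the trajectory of $U_n$.

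Since $b$ does not vanish on $I$, we can take $n$ large and $\delta$ small so that $\dist(U_n,U)\le\eta$ and, for $t\in I$ and $\xi\in\supp\chi$,
\[
|X_n-X|\le\frac r2,\qquad\frac12\le\frac{|k_n|}{|k|}\le2,\qquad|b_n|\ge\frac{|b|}2,\qquad\det F_n\ge\frac{\det F}2 .
\]
Put $a=\eta/\kappa$. By \eqref{eq:kappa}, $a\to0$ as $\delta\to0$, so we may assume $a\le a_0$. Let $U'$ be the solution given by Lemma \ref{lem:glue} for $U_n$ and a small scale $\eps$. By \eqref{eq:cost} with $N=1$, we have $\dist(U',U)\le C_0\eta$.

Fix $t\in I$ and put $h_0=1/|k(t)|$. We have $k_n=F_n^{-T}\xi$, and the sets $\pm F_n^{-T}\supp\chi$ are disjoint. Plancherel's theorem and $b_n\cdot k_n=0$ give
\[
\|\varphi_{h_0}*\curl v(t)\|_{L^2}^2\ge c\,\det F_n\int|\hat\varphi(h_0k_n)|^2|k_n|^2|b_n|^2\chi^2\,d\xi\ge c'\kappa^2\,|k|^2|b|^2\det F .
\]
Hence, for a constant $c_0$ depending only on $d$,
\begin{equation}\label{eq:low}
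h_0^{-d/2}\|\varphi_{h_0}*\curl(av(t))\|_{L^2}\ge5c_0\eta\Gamma .
\end{equation}
By \eqref{eq:g1},
\[
h_0^{-d/2}\|\varphi_{h_0}*\curl(w-av)\|_{L^2}\le C\,\|k\|_{L^\infty}^{d/2}\,C_*\,a\eta .
\]
We fix $\delta$ so small that this is at most $c_0\eta\Gamma$. Only $\eps$ remains to be chosen.

Put $h=\eps h_0$. We have $\curl u'=\curl u_n+(\curl_yw)\big(t,(x-X_n)/\eps\big)$, and $B$ contains $B(X_n(t),r/2)$. Changing variables, we obtain
\[
h^{-d/2}\|\varphi_h*\curl u'(t)\|_{L^2(B)}\ge h_0^{-d/2}\|\varphi_{h_0}*\curl w(t)\|_{L^2(|y|<r/(2\eps))}-h^{-d/2}\|\varphi_h*\curl u_n(t)\|_{L^2}.
\]
As $u_n$ is smooth, the last term is $O(\eps^{2d-d/2})$. As $v(t)$ is uniformly Schwartz, the part of \eqref{eq:low} coming from $|y|\ge r/(2\eps)$ tends to zero with $\eps$. Both limits are uniform in $t\in I$. So, for small $\eps$, we have $h\le r$ and
\[
h^{-d/2}\|\varphi_h*\curl u'(t)\|_{L^2(B)}\ge2c_0\eta\Gamma .
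\]
Finally, $h$ is bounded below on $I$, and $\|\varphi_h*\curl(f-u')\|_{L^2}\le Ch^{-1}\|f-u'\|_{L^2}$. This gives \eqref{eq:growth} for small $\varrho$.
\end{proof}

\begin{prop}[Norm inflation near a smooth solution]\label{prop:infl}
Let $U$ be a smooth solution on $[0,T]$, and let $X$ be its trajectory from $x_0$. Let $t_0\in(0,T]$ and $r,\eta,\Lambda>0$.
\begin{enumerate}[{\rm(a)}]
\item There are a smooth solution $U'$ on $[0,T]$ with $\dist(U',U)\le\eta$, and $\varrho>0$, such that
\[
[\curl f]_B\ge\Lambda\qquad\text{whenever }t\in[t_0,T],\quad B\supset B(X(t),r),\quad\|f-u'(t)\|_{L^2}\le\varrho .
\]
Moreover $p'(0)=p(0)$ and $\dv(u'-u)(0)=0$. If $S(0)$ is constant, then $S'(0)=S(0)$.
\item Suppose that $V_S\nabla p\ne0$ at $(0,x_0)$. There are a smooth solution $U'$ on $[0,T]$ with $\dist(U',U)\le\eta$, an interval $I\subset(0,t_0)$ of positive length, and $\varrho>0$, such that
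\[
[\nabla f]_B\ge\Lambda\qquad\text{whenever }t\in I,\quad B\supset B(X(t),r),\quad\|f-S'(t)\|_{L^2}\le\varrho .
\]
Moreover $(p',u')(0)=(p,u)(0)$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\eta'=\min(1,\eta/C_0)$ and $\Gamma=\Lambda/(c_0\eta')$.

(a) We first remove the vorticity and the entropy gradient along the trajectory. For any history,
\[
\cN(\cH,\zeta)(0)=(b_0\otimes k_0,\ \theta_0k_0,\ 0).
\]
Start from $\cH[U]$, and apply Lemma \ref{lem:acc} finitely many times, with the modes $(e_j,e_i,0)$, $i\ne j$, and $(e_j,0,1)$. This produces an attainable history $\cH=(A,G,g)$ for which $A(0)$ is symmetric and $G(0)=0$. The modes $(e_j,0,1)$ are not needed if $S(0)$ is constant.

For the history of a smooth solution, differentiating \eqref{eq:ql} shows that $\dot G=-A^TG$ and that $\dot A+A^2-g\otimes G$ is symmetric. Therefore
\[
F^TG=G(0),\qquad F^T(A-A^T)F=A(0)-A(0)^T+\int_0^tF^T(g\otimes G-G\otimes g)F\,d\tau .
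\]
These identities pass to uniform limits, so they hold for $\cH$. Thus $G\equiv0$ and $A(t)$ is symmetric for all $t$.

By Lemma \ref{lem:vel}, there is $\mu$ such that the pair $(\cH_\mu,\zeta')$ has $\Gamma_\omega\ge\Gamma$ on $[t_0,T]$. By Lemma \ref{lem:acc}, $\cH_\mu$ is attainable. We conclude by Lemma \ref{lem:growth}, applied with $\eta'$. The assertions on the data hold because every layer has zero pressure and divergence free velocity, and has zero entropy when $\theta_0=0$.

(b) Apply Lemma \ref{lem:ent} to $\cH[U]$, with $\Gamma$ in place of $\Lambda$. Then apply Lemmas \ref{lem:acc} and \ref{lem:growth}. Both modes have $b_0=0$, so only the initial entropy is changed.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Choose $q_n\downarrow1$ with $q_n\le q$, and $s_n\uparrow s_*$ with $s_n>d/2$. Let $\dist_n$ be the distance \eqref{eq:dist} with exponents $q_n,s_n$. Put $c_*=1+\sup|u^0|$.

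Consider the pairs $(B,I)$ in which $B$ is a ball with rational center and rational radius $r$, and $I\subset(0,T]$ is a compact interval with endpoints in $T\mathbb Q$ and $0<|I|\le r/(2c_*)$. List them as $(B_n,I_n)_{n\ge1}$, with each pair repeated infinitely often.

\medskip
\noindent\textbf{Step 1: The sequence of smooth solutions.}
Choose $\eta_0\in(0,\eta]$ so small that every function within $\eta_0$ of $U^0$ in $C([0,T];H^{s_1})$ takes values in a fixed compact subset of $\mathcal O$ and has velocity bounded by $c_*$.

Suppose that $U^0,\dots,U^{n-1}$ and $\varrho_1,\dots,\varrho_{n-1}$ have been constructed. Put
\[
\eta_n=2^{-n}\min\Big\{\eta_0,\ \min_{1\le j<n}\varrho_j,\ \min_{1\le j<n}\frac1{j\,C(U^j,\cK_j)}\Big\},
\]
with the constants from \eqref{eq:ws}. Let $r_n$ be the radius of $B_n$ and let $t_n$ be the left endpoint of $I_n$. Let $X$ be the trajectory of $U^{n-1}$ that passes through the center of $B_n$ at time $t_n$. Since $|u^{n-1}|\le c_*$, we have $B(X(t),r_n/2)\subset B_n$ for $t\in I_n$.

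Proposition \ref{prop:infl}(a) gives a smooth solution $U^n$ on $[0,T]$, and $\varrho_n>0$, such that $\dist_n(U^n,U^{n-1})\le\eta_n$ and
\begin{equation}\label{eq:step}
[\curl f]_{B_n}\ge n\qquad\text{whenever }t\in I_n\text{ and }\|f-u^n(t)\|_{L^2}\le\varrho_n .
\end{equation}
As $\sum\eta_n\le\eta_0$, the bound $|u^n|\le c_*$ persists and the induction continues.

\medskip
\noindent\textbf{Step 2: Convergence.}
The series $\sum_n(U^n-U^{n-1})$ converges in $C([0,T];H^s)$ for every $s<s_*$. Its value at $t=0$ converges in $B^{s_*}_{2,q'}$ for every $q'>1$, and has norm at most $\eta$ in $B^{s_*}_{2,q}$. Let $U=\lim U^n$ and $U_{\rm in}=U(0)$.

The convergence is uniform, so the conservation laws and the entropy identity pass to the limit. Thus $U$ is an entropy solution satisfying (i). The statements on the components of $U_{\rm in}$ follow from Proposition \ref{prop:infl}(a). By the choice of the $\eta_n$,
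\begin{equation}\label{eq:tail}
\sup_t\|U(t)-U^n(t)\|_{L^2}\le\min\Big\{\varrho_n,\ \frac1{n\,C(U^n,\cK_n)}\Big\}.
\end{equation}

\medskip
\noindent\textbf{Step 3: Loss of regularity.}
Let $t\in(0,T]$ and let $B$ be a ball. There is a pair $(B',I')$ in our list with $2B'\subset B$ and $t\in I'$. It equals $(B_n,I_n)$ for infinitely many $n$. By \eqref{eq:step} and \eqref{eq:tail}, $[\omega(t)]_{B'}\ge n$ for all these $n$. Now \eqref{eq:semi} gives (ii).

\medskip
\noindent\textbf{Step 4: Uniqueness.}
Let $U'$ be an entropy solution with datum $U_{\rm in}$. For large $n$, its values and its datum lie in $\cK_n$. By \eqref{eq:ws} and \eqref{eq:tail},
\[
\|U'(t)-U^n(t)\|_{L^2}\le C(U^n,\cK_n)\,\|U(0)-U^n(0)\|_{L^2}\le\frac1n
\]
for almost every $t$ in the common interval. Letting $n\to\infty$ proves (iii). \qed

\subsection{Proof of Theorem \ref{thm:generic}}

(a) Since $B^{s_*}_{2,q}$ embeds in the continuous functions vanishing at infinity, the $\mathcal O$-valued data form an open subset $\mathcal X$ of $\bar U+B^{s_*}_{2,q}$. So $\mathcal X$ is a Baire space. Since $q<\infty$, smooth data are dense in it.

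Let $B$ be a ball with rational center and radius, and let $n\ge1$. Define $\mathcal G_{B,n}\subset\mathcal X$ as the set of data with the following property: every entropy solution on $[0,1/n]$ with values and datum in $\cK_n$ satisfies $[\omega(t)]_B\ge n$ on a set of times of positive measure.

We claim that the interior of $\mathcal G_{B,n}$ is dense. Take a smooth datum and a point $x_0\in B$. Choose $T\le1/n$ and $r>0$ so small that the solution is smooth on $[0,T]$ and that $B(X(t),r)\subset B$ on this interval. Apply Proposition \ref{prop:infl}(a) with $t_0=T/2$ and $\Lambda=n$. It gives a smooth solution $U'$, with datum as close as we wish to the given one, and a number $\varrho>0$.

By \eqref{eq:ws}, every datum in $\mathcal X$ within distance $\varrho/C(U',\cK_n)$ of $U'(0)$ in $L^2$ belongs to $\mathcal G_{B,n}$. These data form a neighborhood of $U'(0)$ in $\mathcal X$, which proves the claim.

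Hence $\bigcap_{B,n}\mathcal G_{B,n}$ is residual. Consider an entropy solution on $[0,\tau]$ with datum in this set. For all large $n$, its values and datum lie in $\cK_n$, and $1/n\le\tau$. Therefore
\[
\operatorname*{ess\,sup}_{0<t<\tau}\,[\omega(t)]_B=\infty
\]
for every rational ball $B$. By \eqref{eq:semi}, this proves (a).

(b) Repeat the argument in the open set of admissible entropies, with $\nabla S$ in place of $\omega$. Use only the rational balls that contain a point $x_0$ with $\nabla p_{\rm in}(x_0)\neq0$. Since $V_S\ne0$, Proposition \ref{prop:infl}(b) applies at $x_0$, and it leaves $p_{\rm in}$ and $u_{\rm in}$ unchanged. Every ball on which $p_{\rm in}$ is not constant contains the double of such a rational ball, so \eqref{eq:semi} again gives the conclusion. \qed

\end{document}
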